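\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Rectifiable strata for harmonic maps to CAT(0) spaces]{Rectifiable strata for harmonic maps to CAT(0) spaces and to arbitrary Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
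We show that the singular strata of a harmonic map from a Riemannian $n$-manifold to a Euclidean building are rectifiable, whether or not the building is locally finite. This follows from a theorem valid for every complete CAT(0) target: the strata of the set of points of order greater than one are rectifiable, and the set where the order is at least $1+\epsilon$ has locally finite $(n-2)$-dimensional Minkowski content. The constants do not depend on the target.
\end{abstract}

\maketitle

\section{Introduction}

Harmonic maps into singular spaces yield rigidity theorems when their singular sets are small enough for a Bochner formula to be integrated. Gromov and Schoen \cite{GS} showed that the singular set has Hausdorff codimension at least two when the target is an $F$-connected complex, for instance a locally finite Euclidean building. The same bound was obtained by Sun \cite{Su} for $\R$-trees, and by Breiner, Dees and Mese \cite{BDM} for all Euclidean buildings. These include the buildings of groups over $\mathbb C((t))$ and the asymptotic cones of symmetric spaces.

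More is known for locally finite targets. For maps from Euclidean domains to $F$-connected complexes, Dees \cite{De} proved that the singular set $\cS(u)$ is $(n-2)$-rectifiable; see \cite{Al} for trees and \cite{Zh} for the related $\mathbb Z/2$ harmonic spinors. Breiner and Dees \cite{BD} then defined strata $\cS^k(u)$ and proved that they are $k$-rectifiable. Stoner and Sun \cite{SS} extended this to Riemannian domains and locally finite DM-complexes. For general buildings of higher rank we know of no result beyond the dimension bound (compare \cite[Section 2]{BD2}). We remove the assumption of local finiteness. Throughout, $(\Omega,g)$ is a connected smooth Riemannian manifold of dimension $n\ge2$, and $0\le k\le n-2$.

\begin{theorem}\label{thm:building}
Let $X$ be a Euclidean building, not necessarily locally finite, or an $F$-connected complex, and let $u:\Omega\to X$ be harmonic. Then $\cS^k(u)$ is countably $k$-rectifiable. Moreover, $\cS(u)=\cS^{n-2}(u)$, and this set is a disjoint union of at most $\dim X$ locally closed pieces. Every compact subset $K$ of a piece satisfies $\operatorname{vol}(B_r(K))\le C(K,u)r^2$ for $r\le1$.
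\end{theorem}

The building structure enters only at points of order one, where $u$ splits by \cite{GS,BDM}. At all other points non-positive curvature is enough. For a nonconstant harmonic map into a CAT(0) space, put
\begin{align*}
\Sigma(u)&:=\{x:\Ord(x)>1\},\\
\Sigma^k(u)&:=\{x\in\Sigma(u):\text{no tangent map at $x$ is $(k+1)$-homogeneous}\}.
\end{align*}

\begin{theorem}\label{thm:cat}
Let $X$ be any complete CAT(0) space and $u:\Omega\to X$ a nonconstant harmonic map.
\begin{enumerate}
\item $\Sigma^k(u)$ is countably $k$-rectifiable. At $\cH^k$-a.e.\ point of $\Sigma^k(u)$, there is one $k$-plane along which all tangent maps are invariant.
\item $\Sigma(u)=\Sigma^{n-2}(u)$. For $K\subset\Omega$ compact and $\epsilon>0$,
\[
\operatorname{vol}\big(B_r(\{x\in K:\Ord(x)\ge1+\epsilon\})\big)\le Cr^2\qquad(0<r\le1).
\]
\end{enumerate}
The constant $C$ depends on $K$, $g$, $\epsilon$ and a bound for the order at a fixed scale near $K$, but not on $X$.
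\end{theorem}

The target need not be locally compact, finite dimensional or locally conical, and no order gap is assumed. The closest earlier result that we know in this generality is the Hausdorff dimension bound of Daskalopoulos and Mese \cite[Corollary 11]{DM}, which has additional hypotheses on tangent maps.

\begin{remark}
One cannot take $\epsilon=0$ in Theorem \ref{thm:cat}, and for $k\le n-3$ the stratum $\cS^k(u)$ can have infinite $\cH^k$ measure in a compact set; see Section \ref{sec:ex}. We do not settle whether the whole of $\cS(u)$ has locally finite $\cH^{n-2}$ measure when $\dim X\ge2$: our bound for one piece may degenerate near another. Our results also do not contain those of \cite{SS}, which treat points of order one in curved complexes.
\end{remark}

We follow the program of Naber and Valtorta \cite{NV,NV2}, adapted to frequency functions by De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV}. The program needs a sharp estimate saying that $u$ is almost invariant along the line through two points at which the order is pinched. In \cite{De,BD,SS} this comes from the cone structure of the target: all relevant points are mapped to the vertex, and the map can be treated as vector valued. In a general target the two points have different images, and there is no linear structure.

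The new ingredient is Proposition \ref{prop:two}, which proves the sharp estimate from triangle comparison. It plays the role of the frequency comparison in \cite{DMSV}. Its proof controls three quantities together: the derivative of $u$ along the line, the distance between the two images, and the difference between the two orders.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} recalls the background and compares $u$, at small scales, with harmonic maps from Euclidean balls.
\item Section \ref{sec:strata} defines the strata and gives the examples.
\item Section \ref{sec:results} states the local results and deduces Theorems \ref{thm:building} and \ref{thm:cat}.
\item Sections \ref{sec:cone} and \ref{sec:flat} contain the two-point estimate and its consequences.
\item Section \ref{sec:proofs} proves the local results, using a packing lemma from Appendix \ref{app}.
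\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{CAT(0) spaces}
All CAT(0) spaces are complete. We write $(1-t)p+tq$ for the point of the geodesic from $p$ to $q$ at distance $t\,d(p,q)$ from $p$. We use three standard inequalities \cite[Section 2.1]{KS1}:
\begin{gather}
d^2(a,(1-t)p+tq)\le(1-t)d^2(a,p)+t\,d^2(a,q)-t(1-t)d^2(p,q),\label{eq:cat}\\
d\big((1-t)p+tq,(1-t)p'+tq'\big)\le(1-t)d(p,p')+t\,d(q,q'),\label{eq:convex}\\
|d^2(a,p)-d^2(a',p)-d^2(a,q)+d^2(a',q)|\le2\,d(a,a')\,d(p,q).\label{eq:quad}
\end{gather}

\subsection{Harmonic maps}
A map is {\bf harmonic} if it locally minimizes the Korevaar--Schoen energy $\cE$. The following facts are in \cite[Sections 2.2--2.4]{KS1} and \cite[Section 2]{GS}; for the pointwise form of (H3) see also \cite{Ki}.
\begin{itemize}
\item[(H1)] The Dirichlet problem on a ball has a unique minimizer. A harmonic map on $B_{(1+t)r}$ is Lipschitz on $B_r$, with constant at most $C(n,t,g)\big(r^{-n}\int_{B_{(1+t)r}}|\nabla u|^2\big)^{1/2}$. The constant is uniform for metrics $C^2$-close to the Euclidean one.
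\item[(H2)] If $u,w$ are harmonic, then $d^2(u,w)$ is subharmonic. In particular $u$ minimizes on every relatively compact ball. Also $\Delta d^2(u,p)\ge2|\nabla u|^2$ for every $p\in X$.
\item[(H3)] If $u$ is locally Lipschitz, then at a.e.\ $y$ there is a nonnegative symmetric bilinear form $\pi=\pi^u_y$ with $d^2(u(y+z),u(y))=\pi(z,z)+o(|z|^2)$, and $|\nabla u|^2=\operatorname{tr}_g\pi$. We write $|z|_\pi=\pi(z,z)^{1/2}$.
\item[(H4)] If $u,w$ have the same trace, so does $m=\frac12u+\frac12w$, and
$\cE(m)\le\frac12\cE(u)+\frac12\cE(w)-\frac14\int|\nabla d(u,w)|^2$.
\end{itemize}

\subsection{Order and adjusted order}
In local arguments $B_r(x)$ is a Euclidean ball, $\cB_r(x)$ is a geodesic ball, and $g_0$ is the Euclidean metric. Let $u$ be harmonic and nonconstant. Fix $x$, put $f=d(u,u(x))$, and let $Z$ be the radial field $r\partial_r$ about $x$. Set
\begin{align*}
E&=r^{2-n}\int_{\cB_r(x)}|\nabla u|^2,& H&=r^{1-n}\int_{\partial\cB_r(x)}f^2,\\
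G_1&=r^{1-n}\int_{\partial\cB_r(x)}f\,Zf,& G_2&=r^{1-n}\int_{\partial\cB_r(x)}\pi(Z,Z),
\end{align*}
and $\Ord(x,r)=E(x,r)/H(x,r)$. Suppose that $g$ is defined on $B_4$ with $\|g-g_0\|_{C^3}\le\epsilon_n$, a small dimensional constant, and that $x\in\overline B_1$. For a.e.\ $r\le1$ the variation formulas give
\begin{equation}\label{eq:var}
|rH'-2G_1|\le crH,\qquad|rE'-2G_2|\le crE,\qquad E\le G_1,\qquad G_1^2\le HG_2,
\end{equation}
with $c=c(n)$. For $g=g_0$ these hold at all radii with $c=0$. Moreover $H>0$, and the {\bf order} $\Ord(x)=\lim_{r\to0}\Ord(x,r)$ is at least $1$. See \cite[Sections 2--3]{GS}, and \cite[Section 2]{BDM} for general CAT(0) targets.

\begin{lemma}\label{lem:mono}
The function $e^{2cr}\Ord(x,r)$ is nondecreasing, and for $s<r$
\begin{equation}\label{eq:doubling}
\left|\log\frac{H(x,r)}{H(x,s)}-2\int_s^r\Ord(x,t)\frac{dt}t\right|\le\log\frac{\Ord(x,r)}{\Ord(x,s)}+3cr.
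\end{equation}
If $g=g_0$ and $\alpha\in\R$, the nonnegative function
\begin{equation}\label{eq:defect}
h=\big(\pi(Z,Z)-(Zf)^2\big)+(Zf-\alpha f)^2
\end{equation}
satisfies, for a.e.\ $r$,
\begin{equation}\label{eq:defectbound}
r^{1-n}\int_{\partial B_r(x)}h\le H\big(r\,\partial_r\Ord+2(\Ord-\alpha)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=G_1/H\ge\Ord$. By \eqref{eq:var},
\[
r(\log\Ord)'+2cr\ge2\kappa^2/\Ord-2\kappa\ge2(\kappa-\Ord)\ge0,\qquad|r(\log H)'-2\kappa|\le cr.
\]
Integration gives the first two claims. If $c=0$, then
\[
\tfrac12r\,\partial_r\Ord=G_2/H-\kappa\Ord\ge(G_2/H-\kappa^2)+(\kappa-\Ord)^2.
\]
The left side of \eqref{eq:defectbound} equals $H\big((G_2/H-\kappa^2)+(\kappa-\alpha)^2\big)$, and the last claim follows.
\end{proof}

Put $\gamma=1/(n+2)$, and define the {\bf adjusted order}
\[
\cN(x,r)=e^{2cr}\Ord(x,r)+r^\gamma.
\]
It is continuous, increasing in $r$, and tends to $\Ord(x)$ as $r\to0$. The term $r^\gamma$ will absorb the errors caused by the metric. Our standing assumption in local statements is
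\begin{equation}\tag{$\star$}\label{eq:star}
\begin{gathered}
u:(B_4,g)\to X\text{ is harmonic and nonconstant},\qquad\|g-g_0\|_{C^3}\le\epsilon_n,\\
\cN(x,1)\le\Lambda\quad\text{for all }x\in\overline B_1.
\end{gathered}
\end{equation}
After scaling the metric, every point of $\Omega$ is the center of a chart in which \eqref{eq:star} holds for some $\Lambda$.

\subsection{Rescalings and tangent maps}
Let $A_x=g(x)^{-1/2}$, so that $\|A_x^{\pm1}\|\le2$. The rescaling $u_{x,r}(y)=u(x+rA_xy)$ is regarded as a map into $(X,H(x,r)^{-1/2}d)$. It is harmonic for a metric which is within $O(r)$ of $g_0$ in $C^2$ on bounded sets.

\begin{lemma}\label{lem:replace}
Assume \eqref{eq:star} and fix $K\ge2$. There are $r_0,C>0$, depending on $n,\Lambda,K$, with the following property. For $x\in\overline B_1$ and $r\le r_0$, the map $\tilde u=u_{x,r}$ is $C$-Lipschitz on $B_{4K}$. The $g_0$-minimizer $w$ on $B_{4K}$ with the same trace satisfies
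\[
\cE_{g_0}(\tilde u)-\cE_{g_0}(w)\le Cr,\qquad\sup_{B_{3K}}d(\tilde u,w)+\int_{B_{3K}}|\pi^{\tilde u}-\pi^w|\le Cr^\gamma.
\]
If $y\in B_K$, $z=x+rA_xy\in\overline B_1$ and $K^{-1}\le s\le K$, then
\[
|\Ord_w(y,s)-\cN(z,rs)|\le Cr^\gamma.
\]
\end{lemma}

\begin{proof}
At centers in $\overline B_1$, the quantities $E$ and $H$ are comparable, and they are doubling by \eqref{eq:doubling}. Comparing energies on nested balls gives $C^{-1}\le H(z,rs)/H(x,r)\le C$. With (H1), doubling also gives the Lipschitz bound.

The two energies differ by a factor $1+O(r)$, and $\tilde u$ minimizes one of them. Hence $\cE_{g_0}(\tilde u)-\cE_{g_0}(w)\le Cr$. The midpoint map $m$ has $\cE_{g_0}(m)\ge\cE_{g_0}(w)$, so (H4) and the Poincar\'e inequality give $\int d^2(\tilde u,w)\le Cr$. Both maps are $C$-Lipschitz on $B_{7K/2}$, so $\sup_{B_{3K}}d(\tilde u,w)\le Cr^{1/(n+2)}$.

For a unit vector $e$, \eqref{eq:convex} gives
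\[
|e|^2_{\pi^m}\le\tfrac12|e|^2_{\pi^{\tilde u}}+\tfrac12|e|^2_{\pi^w}-\tfrac14\big(|e|_{\pi^{\tilde u}}-|e|_{\pi^w}\big)^2.
\]
Summing over an orthonormal basis and integrating, we get $\int(|e|_{\pi^{\tilde u}}-|e|_{\pi^w})^2\le Cr$. By polarization, $\int|\pi^{\tilde u}-\pi^w|\le Cr^{1/2}$.

Finally, geodesic polar coordinates about $y$ are within $O(r)$ of Euclidean ones in $C^1$. So the energies and heights of $\tilde u$ and $w$ at $(y,s)$ differ by at most $Cr^\gamma$. The heights are bounded below, and the last claim follows.
\end{proof}

Let $u_j$ satisfy \eqref{eq:star} with the same $\Lambda$, where metrics and targets may vary. Let $x_j\in\overline B_1$ and $r_j\to0$. By Lemma \ref{lem:replace}, the rescalings $\tilde u_j=(u_j)_{x_j,r_j}$ are locally uniformly Lipschitz and asymptotically minimizing for $g_0$. By \cite[Proposition 3.7 and Theorem 3.11]{KS2}, a subsequence has a {\bf blow-up limit}. This is a nonconstant harmonic map $u_*$ from $\R^n$ to a CAT(0) space such that $d(\tilde u_j(\cdot),\tilde u_j(\cdot))\to d(u_*(\cdot),u_*(\cdot))$ locally uniformly and $\pi^{\tilde u_j}\to\pi^{u_*}$ weakly. In particular, if $y_j\to y$ and $z_j=x_j+r_jA_{x_j}y_j\in\overline B_1$, then
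\begin{equation}\label{eq:ordconv}
\cN_{u_j}(z_j,r_js)\to\Ord_{u_*}(y,s)\qquad\text{for every }s>0.
\end{equation}

When $u_j=u$ and $x_j=x$, we call $u_*|B_1$ a {\bf tangent map} at $x$. It is {\bf $k$-homogeneous} if it is invariant along a $k$-dimensional subspace $V$, that is, if $\pi^{u_*}(v,v)=0$ a.e.\ in $B_1$ for all $v\in V$. For $F$-connected targets these are the notions used in \cite{BD}.

\subsection{Buildings and $F$-connected complexes}
Euclidean buildings are understood as in \cite{KL,BDM}, and $F$-connected complexes as in \cite{GS,BD}. Let $X$ be either, of dimension $N$. A point is {\bf regular} for $u:\Omega\to X$ if some neighborhood of it is mapped into one apartment (respectively, into a totally geodesic subcomplex isometric to a subset of $\R^N$). The remaining points form the closed set $\cS(u)$.

We say that $u$ {\bf splits with $\R^j$ factor} on a ball $B$ if $u(B)$ lies in a convex subset of $X$ isometric to $\R^j\times Y$, where $Y$ is a building (respectively, an $F$-connected complex) of dimension $N-j$. For complexes we identify, as usual, a neighborhood of a point with a neighborhood of the vertex of its tangent cone. Then $u|B=(u_1,u_2)$, and both components are harmonic.

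\begin{theorem}[{\cite[Theorem 6.3]{GS}, \cite[Theorem 6.6]{BDM}}]\label{thm:split}
Let $u$ be a nonconstant harmonic map into such an $X$. Locally in $\Omega$ there is $\epsilon>0$ such that the order at each point is either $1$ or at least $1+\epsilon$. Near a point of order $1$, the map splits with $\R^j$ factor for some $j\ge1$.
\end{theorem}

\section{The Singular Strata}\label{sec:strata}

\subsection{Defining the strata}
The following definition is due to Breiner and Dees \cite{BD}; it makes equal sense for general buildings.

\begin{definition}
Let $J(x)$ be the largest $j$ such that $u$ splits with $\R^j$ factor on some ball about $x$. Call a splitting with this $j$ {\bf optimal at $x$}. Put $F_j=\{x\in\cS(u):J(x)=j\}$ for $0\le j\le N-1$. A point $x\in\cS(u)$ belongs to $\cS^k(u)$ if, for every splitting $(u_1,u_2)$ optimal at $x$, no tangent map of $u_2$ at $x$ is $(k+1)$-homogeneous.
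\end{definition}

The sets $F_j$ partition $\cS(u)$. They are locally closed, because each set $\{J\ge j\}$ is open.

\subsection{Examples}\label{sec:ex}
Both examples use the following observation. A locally Lipschitz map which is harmonic off a closed set of zero capacity is harmonic. Indeed, if $w$ is the minimizer on a ball with the same trace, then $d^2(u,w)$ is bounded and subharmonic off that set. It is therefore subharmonic, and so vanishes.

\begin{example}
Let $k\le n-3$ and $m=n-k-2\ge1$. Use coordinates $(x,t,z,y)\in\R^m\times\R\times\R\times\R^k$ on the unit ball. Let $\phi(t)\ge0$ be smooth with $|\phi''|<1$, and put
\[
\psi=|x|^2-mz^2+\phi(t),\qquad\sigma=\operatorname{diag}(1-\tfrac12\phi''(t),1,\dots,1).
\]
Then $\operatorname{div}(\sigma\nabla\psi)=0$, so $\psi$ is harmonic for $g=(\det\sigma)^{1/(n-2)}\sigma^{-1}$.

Define a map $u$ to a tripod, at distance $|\psi|$ from the vertex, by sending the sets $\{\psi>0\}$, $\{\psi<0,z>0\}$ and $\{\psi<0,z<0\}$ to the three legs. This is well defined since $\psi\ge0$ on $\{z=0\}$. Off the set $\{x=0,z=0,\phi(t)=0\}$, the map is locally the function $\psi$ with values in a geodesic. Thus $u$ is harmonic, and that set is $\cS(u)$.

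Now take $\phi$ to be a small multiple of $e^{-1/t^2}\sin^2(1/t)$. At each zero $t\ne0$ of $\phi$, the Hessian of $\psi$ in $(x,t,z)$ is nondegenerate. Hence $\cS^k(u)$ contains infinitely many parallel $k$-discs accumulating at the origin, and its $\cH^k$ measure is not locally finite.
\end{example}

\begin{example}
Let $X$ be $\mathbb C$ with the metric $\prod_{j\ge1}|z-1/j|^{2\epsilon_j}|dz|^2$, where $\epsilon_j=2^{-j}$. The logarithm of the conformal factor is subharmonic, so $X$ is CAT(0) \cite{Re}. The identity $\mathbb C\to X$ is locally Lipschitz, and it is holomorphic in flat charts off a countable closed set. So it is harmonic. It has order $1+\epsilon_j$ at $1/j$, and $\Sigma(u)$ is not locally finite.
\end{example}

\subsection{Almost symmetry and quantitative strata}
Blow-up limits have varying targets, so we measure symmetry by means of $\pi$. Assume \eqref{eq:star}, and consider the quadratic form on $\R^n$
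\[
Q_{x,r}(v)=\int_{\cB_r(x)}\pi(v,v)\Big/\int_{\cB_r(x)}|\nabla u|^2,
\]
with eigenvalues $\lambda_1(x,r)\le\dots\le\lambda_n(x,r)$. In the setting of \eqref{eq:ordconv}, $Q_{z_j,r_js}(A_{x_j}v)$ converges to the corresponding form $Q^*_{y,s}(v)$ of $u_*$.

\begin{definition}
Let $0<\eta<1$. The map $u$ is {\bf $(\eta,r,k)$-symmetric} at $x$ if
\[
\cN(x,r)-\cN(x,\eta r)<\eta\qquad\text{and}\qquad\lambda_k(x,r)<\eta.
\]
Let $\Sigma^k_\eta$ be the set of $x\in\overline B_1$ such that $\Ord(x)\ge1+\eta$ and $u$ is not $(\eta,r,k+1)$-symmetric at $x$ for any $r\in(0,\eta]$.
\end{definition}

The set $\Sigma^k_\eta$ is compact, and it increases as $\eta$ decreases.

\begin{proposition}\label{prop:strata}
We have $\Sigma^k(u)\cap\overline B_1=\bigcup_{\eta>0}\Sigma^k_\eta$. For each $\epsilon>0$ there is $\eta=\eta(n,\Lambda,\epsilon)>0$ with $\{x\in\overline B_1:\Ord(x)\ge1+\epsilon\}\subset\Sigma^{n-2}_\eta$.
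\end{proposition}

\begin{proof}
Some tangent map at $x$ is $(k+1)$-homogeneous if and only if $\liminf_{r\to0}\lambda_{k+1}(x,r)=0$. Also $\cN(x,r)-\cN(x,\eta r)\to0$ as $r\to0$. This gives the first claim.

If the second fails, there are maps $u_j$, points $x_j$ of order at least $1+\epsilon$, and $r_j\to0$, with $\lambda_{n-1}(x_j,r_j)\to0$. On $B_1$, a blow-up limit $u_*$ then depends on a single variable. Its squared distance to the geodesic with the same endpoints is convex in that variable by (H2), so $u_*$ is a constant speed geodesic. Hence $\Ord_{u_*}(0,\frac12)=1$, which contradicts \eqref{eq:ordconv}.
\end{proof}

\section{Local and Global Results}\label{sec:results}

\subsection{Local results}
In the next two theorems $X$ is any CAT(0) space, $u$ satisfies \eqref{eq:star}, and $0<\eta<1$.

\begin{theorem}\label{thm:mink}
There is $C=C(n,\Lambda,\eta)$ such that, for $0<r\le R\le1$ and every $x$, the set $\Sigma^k_\eta\cap B_R(x)$ can be covered by $C(R/r)^k$ balls of radius $r$. Consequently, after enlarging $C$,
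\[
|B_r(\Sigma^k_\eta)|\le Cr^{n-k},\qquad\cH^k(\Sigma^k_\eta\cap B_R(x))\le CR^k.
\]
\end{theorem}

\begin{theorem}\label{thm:rect}
The set $\Sigma^k_\eta$ is $k$-rectifiable. At $\cH^k$-a.e.\ $x\in\Sigma^k_\eta$ there is a $k$-dimensional subspace along which every tangent map at $x$ is invariant.
\end{theorem}

\subsection{Global results}

\begin{proof}[Proof of Theorem \ref{thm:cat}]
Cover $\Omega$ by the unit balls of countably many charts satisfying \eqref{eq:star}; finitely many suffice for $K$. In each chart, combine Proposition \ref{prop:strata} with Theorems \ref{thm:mink} and \ref{thm:rect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:building}]
Let $x\in F_j$, and fix a splitting $(u_1,u_2):B\to\R^j\times Y$ which is optimal at $x$. The map $u_2$ is nonconstant, since otherwise $x$ would be regular. The splitting is also optimal at every $y\in F_j\cap B$.

If $\Ord_{u_2}(y)=1$ at such a point, then Theorem \ref{thm:split} splits a further Euclidean factor from $u_2$ near $y$. This contradicts $J(y)=j$. So, after shrinking $B$, there is $\epsilon>0$ with
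\[
F_j\cap B\subset\{\Ord_{u_2}\ge1+\epsilon\},\qquad\cS^k(u)\cap F_j\cap B\subset\Sigma^k(u_2).
\]
Apply Theorem \ref{thm:cat} to $u_2$. Countably many such balls cover $F_j$, and finitely many cover a compact subset of $F_j$. This gives the rectifiability and the volume bound. Finally, $x\in\Sigma(u_2)=\Sigma^{n-2}(u_2)$ for every optimal splitting, so $x\in\cS^{n-2}(u)$.
\end{proof}

\section{Cone Splitting}\label{sec:cone}

\subsection{The two-point estimate}

\begin{proposition}\label{prop:two}
Given $n,\Lambda$ and $\eta>0$, there are $L_0,C_0$ with the following property. Let $u:(B_{2L_0},g_0)\to X$ be a nonconstant harmonic map into a CAT(0) space. Let $x_1=0$ and $x_2=v$, with $|v|\le1$. Suppose that $1+\eta\le\Ord(x_i,1)$ and $\Ord(x_i,L_0)\le\Lambda$ for $i=1,2$. Then
\[
\int_{B_1}\pi(v,v)\le C_0W\int_{B_1}|\nabla u|^2,\qquad W:=\sum_{i=1}^2\big(\Ord(x_i,L_0)-\Ord(x_i,1)\big).
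\]
\end{proposition}

\begin{proof}
We write $L=L_0\ge100$, and choose it at the end. Constants $C$ depend only on $n$ and $\Lambda$. The symbol $\omega$ denotes any quantity bounded by $C(n,\Lambda,\eta,L)W^{1/2}$. Since $\pi(v,v)\le|\nabla u|^2$, we may assume that $W\log L\le1$. Put
\begin{gather*}
p_i=u(x_i),\quad f_i=d(u,p_i),\quad Z_i(y)=y-x_i,\quad H_i(r)=H(x_i,r),\\
\alpha_i=\Ord(x_i,1),\quad\alpha=\alpha_1,\quad\theta=|\alpha_1-\alpha_2|,\quad b=d(p_1,p_2).
\end{gather*}
Scale the target so that $H_1(1)=1$. By \eqref{eq:doubling},
\begin{equation}\label{eq:power}
\left|\log\frac{H_i(r)}{H_i(1)}-2\alpha_i\log r\right|\le3W\log L\le3\qquad(1\le r\le L).
\end{equation}
For $1\le r\le L/2$ we have $H_1(r)\le E(x_1,r)\le CE(x_2,2r)\le CH_2(r)$, and likewise with the indices exchanged. Thus
\begin{equation}\label{eq:size}
C^{-1}r^{2\alpha}\le H_i(r)\le Cr^{2\alpha}\qquad(1\le r\le L/2).
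\end{equation}
Let $h_i$ be the function \eqref{eq:defect} with center $x_i$ and exponent $\alpha_i$. Integrating \eqref{eq:defectbound} gives
\begin{equation}\label{eq:hsmall}
\int_{B_L(x_i)\setminus B_1(x_i)}h_i\le\omega^2.
\end{equation}
Finally, let $a(r)$ be the essential supremum of $|v|_\pi$ on $B_r$. Then $d(u(y),u(y+tv))\le t\,a(r)$ whenever $t>0$ and the segment from $y$ to $y+tv$ lies in $\overline B_r$. In particular $b\le a(1)$.

\smallskip
\emph{Step 1: $a$ is controlled by $\theta$ and $b$.} Work at a point where (H3) holds and the $f_i$ are differentiable, and let $\ell_i=f_i\,df_i$. Since $|\ell_i(z)|\le f_i|z|_\pi$, the quadratic form
\[
(z,t)\mapsto\pi(z,z)+2t\ell_i(z)+t^2f_i^2
\]
is nonnegative. Its value at $(Z_i,-\alpha_i)$ is $h_i$. Pairing this vector with $(v,0)$, the Cauchy--Schwarz inequality gives
\[
|\pi(Z_i,v)-\alpha_i\ell_i(v)|\le h_i^{1/2}|v|_\pi.
\]
Apply \eqref{eq:quad} to $u(y+tv),u(y),p_1,p_2$ and let $t\to0$. This gives $|\ell_1(v)-\ell_2(v)|\le b|v|_\pi$. Since $v=Z_1-Z_2$, we obtain
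\begin{equation}\label{eq:pointwise}
|v|_\pi\le h_1^{1/2}+h_2^{1/2}+\theta f_1+\Lambda b\qquad\text{a.e.}
\end{equation}

Translates of $u$ are harmonic, so $t^{-2}d^2(u(\cdot+tv),u)$ is subharmonic by (H2). These functions converge to $\pi(v,v)$ a.e.\ and locally boundedly, so $\pi(v,v)$ is subharmonic too. Hence $a(r)^2\le C\fint_{B_{4r}\setminus B_{3r}}\pi(v,v)$. By \eqref{eq:size}, \eqref{eq:hsmall} and \eqref{eq:pointwise},
\begin{equation}\label{eq:step1}
a(r)\le C(\theta r^\alpha+b)+\omega\qquad(1\le r\le L/8).
\end{equation}

\smallskip
\emph{Step 2: $b$ is controlled by $\theta$.} Let $\Phi_s(q)=(1-e^{-\alpha s})p_1+e^{-\alpha s}q$. These maps form a semigroup, and $\Phi_s$ is $e^{-\alpha s}$-Lipschitz by \eqref{eq:convex}. For $2\le T\le L/40$ and $2\le|y|\le5$, put
\[
\beta(y)=d\big(u(y),\Phi_{\log T}(u(Ty))\big).
\]
We claim that, for a.e.\ such $y$,
\begin{equation}\label{eq:ray}
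\beta(y)\le\int_1^Th_1(ty)^{1/2}\,\frac{dt}t.
\end{equation}
To see this, let $\xi(s)=u(e^{-s}Ty)$ and $\varphi(s)=d^2(\xi(s),p_1)$. For $\tau>0$ put $t=1-e^{-\alpha\tau}$. By \eqref{eq:cat}, for a.e.\ $s$,
\begin{align*}
d^2\big(\xi(s+\tau),\Phi_\tau\xi(s)\big)&\le(1-t)d^2(\xi(s+\tau),\xi(s))+t\big(\varphi(s+\tau)-\varphi(s)\big)+t^2\varphi(s)\\
&=\tau^2\big(\pi(Z_1,Z_1)-2\alpha f_1Z_1f_1+\alpha^2f_1^2\big)+o(\tau^2)\\
&=\tau^2h_1(e^{-s}Ty)+o(\tau^2).
\end{align*}
As $\Phi_\tau$ is $1$-Lipschitz, the Lipschitz function $s\mapsto d(\xi(s),\Phi_s\xi(0))$ has derivative at most $h_1(e^{-s}Ty)^{1/2}$. Integrating over $[0,\log T]$ proves \eqref{eq:ray}. By \eqref{eq:hsmall}, the $L^2$ norm of $\beta$ on $B_5\setminus B_2$ is at most $\omega$.

For $y\in B_4\setminus B_3$ we now have
\begin{align*}
d(u(y),u(y+v))&\le\beta(y)+\beta(y+v)+T^{-\alpha}d(u(Ty),u(Ty+Tv))\\
&\le\beta(y)+\beta(y+v)+T^{1-\alpha}a(5T).
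\end{align*}
The square of the left side is subharmonic in $y$, and equals $b^2$ at $y=0$. The mean value inequality, \eqref{eq:step1} and $\alpha\ge1+\eta$ therefore give
\[
b\le T^{1-\alpha}a(5T)+\omega\le CT\theta+CT^{-\eta}b+\omega.
\]
Fix $T=T(n,\Lambda,\eta)$ with $CT^{-\eta}\le\frac12$, and require $L\ge40T$. Then $b\le2CT\theta+\omega$, and \eqref{eq:step1} becomes
\begin{equation}\label{eq:step2}
a(r)\le C_1\theta r^\alpha+\omega\qquad(1\le r\le L/8),
\end{equation}
where $C_1=C_1(n,\Lambda,\eta)$ does not depend on $L$.

\smallskip
\emph{Step 3: $\theta$ is small.} Let $1\le r\le L/16$. For $|y|=r$,
\[
|f_2(y+v)-f_1(y)|\le d(u(y+v),u(y))+b\le2a(2r).
\]
Hence $|H_1(r)^{1/2}-H_2(r)^{1/2}|\le Ca(2r)$. By \eqref{eq:size} and \eqref{eq:step2},
\[
|\log H_1(r)-\log H_2(r)|\le C_2\theta+\omega,
\]
with $C_2=C_2(n,\Lambda,\eta)$ independent of $L$. Use this at $r=1$ and at $r=L/16$, and compare with \eqref{eq:power}. We find
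\[
2\theta\log(L/16)\le2C_2\theta+\omega.
\]
Choose $L$ so large that $\log(L/16)\ge C_2+1$. Then $\theta\le\omega$, and \eqref{eq:step2} gives $a(1)\le\omega$. Since $\int_{B_1}|\nabla u|^2=\alpha\ge1$, the proof is complete.
\end{proof}

From now on we assume \eqref{eq:star}, fix $\eta$ and $k$, and write $S=\Sigma^k_\eta$. Let $L_0$ be given by Proposition \ref{prop:two} for $(n,\Lambda+1,\eta/2)$, and put $L=\max\{2L_0,1/\eta\}$. The {\bf pinching} at $(x,s)$ is
\[
W(x,s)=\cN(x,Ls)-\cN(x,s/L).
\]
By monotonicity, for $0<s_1<s_2\le1/L$,
\begin{equation}\label{eq:dini}
\int_{s_1}^{s_2}W(x,s)\frac{ds}s\le2\log L\,\big(\cN(x,Ls_2)-\cN(x,s_1/L)\big).
\end{equation}

\begin{corollary}\label{cor:two}
There are $C$ and $0<s_0\le1/(2L)$, depending on $n,\Lambda,\eta$, such that for $x,y\in S$ with $|x-y|\le s\le s_0$,
\[
Q_{x,2s}(y-x)\le Cs^2\big(W(x,s)+W(y,s)\big).
\]
\end{corollary}

\begin{proof}
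Apply Lemma \ref{lem:replace} with $r=2s$ and $K=L_0$, and let $v=A_x^{-1}(y-x)/r$. For $s_0$ small, the map $w$ and the points $0,v$ satisfy the hypotheses of Proposition \ref{prop:two} for $(n,\Lambda+1,\eta/2)$. Their total pinching is at most $W(x,s)+W(y,s)+Cs^\gamma$. Transferring the conclusion from $\pi^w$ to $\pi^{\tilde u}$ costs a further $Cs^\gamma$. Finally, $s^\gamma\le CW(x,s)$ by the definition of $\cN$.
\end{proof}

\subsection{Spanning and pinching}
The next lemma is the analogue of the basic dichotomy in \cite{NV,NV2}. A $(-1)$-plane is understood to be empty.

\begin{lemma}\label{lem:dich}
Given $\rho,\epsilon\in(0,1)$, the following holds for all sufficiently small $\delta>0$, depending on $n,\Lambda,\eta,\rho,\epsilon$. Let $U\subset S$ lie in a ball of radius $r\le\delta^2$, and suppose that $\cN(y,r/\delta)\le M\le\Lambda$ for all $y\in U$. Then at least one of the following holds.
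\begin{enumerate}
\item[(i)] $\cN(y,\epsilon r)\ge M-\epsilon$ for every $y\in U$.
\item[(ii)] The set $F=\{y\in U:\cN(y,\delta r)\ge M-\delta\}$ lies within distance $\rho r$ of an affine $(k-1)$-plane.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that both fail for maps $u_j$ and $\delta_j\to0$. As (ii) fails, there are $x^j_0,\dots,x^j_k\in F_j$, each at distance at least $\rho r_j$ from the affine span of its predecessors. As (i) fails, there is $y^j\in U_j$ with $\cN(y^j,\epsilon r_j)<M_j-\epsilon$.

Rescale at $(x_0^j,r_j)$ and pass to a blow-up limit $u_*$, with $M_j\to M$. The rescaled points converge to points $x_0=0,x_1,\dots,x_k$ and $y$, where the $x_i$ span a $k$-dimensional subspace $V$. By \eqref{eq:ordconv}, for all $s>0$,
\[
\Ord_{u_*}(x_i,s)=M\ge1+\eta,\qquad1+\eta\le\Ord_{u_*}(y,s)\le M,\qquad\Ord_{u_*}(y,\epsilon)\le M-\epsilon.
\]
Proposition \ref{prop:two}, applied at all large scales, shows that $u_*$ is invariant along $V$. In particular $y\notin V$.

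Let $f=d(u_*,u_*(0))$ and $Z(z)=z$. By \eqref{eq:defectbound}, the function $h$ with center $0$ and exponent $M$ vanishes a.e. Thus $f$ is homogeneous of degree $M$, and $|Z|_\pi=Mf$ a.e. By \eqref{eq:doubling} and (H1), the Lipschitz constant of $u_*$ on $B_s(y)$ is $O(s^\eta)$ as $s\to0$. So $f$ has derivative zero at $y$, and homogeneity forces $f(y)=0$.

Therefore $f=d(u_*,u_*(y))$, and
\[
\int_{B_s(y)}f^2\le s^nH(y,s)\le s^2\int_{B_s(y)}|\nabla u_*|^2.
\]
On $B_s(y)$, the constant vector $y$ satisfies $|y|_\pi\le|Z|_\pi+s|\nabla u_*|=Mf+s|\nabla u_*|$. Hence $Q^*_{y,s}(y)\le Cs^2$. Since $Q^*_{y,s}$ vanishes on $V$, it tends to zero on the $(k+1)$-dimensional space $V+\R y$ as $s\to0$. Also $\Ord_{u_*}(y,s)-\Ord_{u_*}(y,\eta s)\to0$.

Fix $s$ small. Then for large $j$ the map $u_j$ is $(\eta,sr_j,k+1)$-symmetric at $y^j$, and $sr_j\le\eta$. This contradicts $y^j\in\Sigma^k_\eta(u_j)$.
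\end{proof}

\section{The Mean Flatness}\label{sec:flat}

For a Radon measure $\mu$ on $\R^n$, the mean flatness is
\[
D^k_\mu(x,s)=\inf_Vs^{-k-2}\int_{B_s(x)}\dist^2(y,V)\,d\mu(y),
\]
where $V$ ranges over affine $k$-planes.

\begin{lemma}\label{lem:flat}
There is $C=C(n,\Lambda,\eta)$ with the following property. For $x\in S$ and $s\le s_0$ there is an affine $k$-plane $V\ni x$ such that
\begin{equation}\label{eq:dist}
\dist^2(y,V)\le Cs^2\big(W(x,s)+W(y,s)\big)\qquad\text{for all }y\in S\cap\overline B_s(x).
\end{equation}
Hence, for every Radon measure $\mu$ supported in $S$,
\begin{equation}\label{eq:beta}
D^k_\mu(x,s)\le Cs^{-k}\int_{B_s(x)}\big(W(x,s)+W(y,s)\big)\,d\mu(y).
\end{equation}
\end{lemma}

\begin{proof}
If $W(x,s)\ge\eta$, any plane through $x$ will do. Otherwise $\cN(x,2s)-\cN(x,2\eta s)<\eta$. Since $x\in S$ and $2s\le\eta$, it follows that $\lambda_{k+1}(x,2s)\ge\eta$. Let $V-x$ be spanned by the first $k$ eigenvectors of $Q_{x,2s}$. Then $\eta\dist^2(y,V)\le Q_{x,2s}(y-x)$, and Corollary \ref{cor:two} applies.
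\end{proof}

\section{Proofs of Theorems \ref{thm:mink} and \ref{thm:rect}}\label{sec:proofs}

We prove the following packing estimate in the appendix.

\begin{lemma}\label{lem:pack}
There are $\epsilon_0=\epsilon_0(n,\Lambda,\eta)>0$ and $C(n)$ with the following property. Let $B_{r_i}(x_i)$ be finitely many disjoint balls with $x_i\in S\cap B_R(x)$ and $r_i\le R\le s_0/2$. If $\cN(x_i,2LR)-\cN(x_i,r_i/L)\le\epsilon_0$ for all $i$, then $\sum r_i^k\le C(n)R^k$.
\end{lemma}

The next proof is the covering argument of \cite{NV,NV2}, arranged as a single recursive inequality.

\begin{proof}[Proof of Theorem \ref{thm:mink}]
Let $\rho=\rho(n)$ be chosen below, and put $\epsilon=\min\{\epsilon_0,1/(10L)\}$. Take $\delta$ from Lemma \ref{lem:dich}, with $\delta\le\min\{\rho,s_0/2\}$. Then $2L\le1/\delta$.

Fix $r\in(0,\delta^2]$. For $M\le\Lambda$, let $\Gamma(M)$ be the least constant with the following property. If $r\le R\le\delta^2$, if $U\subset S$ lies in a ball of radius $R$, and if $\cN(\cdot,R/\delta)\le M$ on $U$, then $U$ can be covered by at most $\Gamma(M)(R/r)^k$ balls of radius $r$. Clearly $\Gamma(M)<\infty$, and $\Gamma(M)=0$ for $M<1$. We claim that
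\begin{equation}\label{eq:rec}
\Gamma(M)\le C(n,\delta)\big(1+\Gamma(M-\delta)\big).
\end{equation}

Let $U$ and $R$ be as above. For $y\in U$, let $s_y$ be the largest $s\in\{R,R/2,R/4,\dots\}$ such that either $s\le r/\delta^2$, or alternative (ii) of Lemma \ref{lem:dich} holds for $U\cap B_s(y)$ at scale $s$. Note that $s_y\ge r$. If $s_y<R$, then alternative (i) holds at scale $2s_y$, and so
\[
\cN(y,s_y/(5L))\ge\cN(y,2\epsilon s_y)\ge M-\epsilon_0.
\]
By Vitali's lemma, choose finitely many $y_i\in U$, with $s_i=s_{y_i}$, such that the balls $B_{s_i}(y_i)$ cover $U$ and the balls $B_{s_i/5}(y_i)$ are disjoint. At most $C(n)$ of them have $s_i=R$, and Lemma \ref{lem:pack} applies to the rest. Therefore
\[
\sum s_i^k\le C_1(n)R^k.
\]

We now cover each set $U_i=U\cap B_{s_i}(y_i)$ by balls of radius $r$. If $s_i\le r/\delta^2$, then $C(n,\delta)\le C(n,\delta)(s_i/r)^k$ balls suffice. Otherwise (ii) holds; let $U_i'$ be the set $F$ appearing there.
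\begin{itemize}
\item $U_i'$ is covered by $C_2(n)\rho^{1-k}$ balls of radius $\rho s_i\ge r$. So it is covered by $C_2\rho\,\Gamma(M)(s_i/r)^k$ balls of radius $r$.
\item On $U_i\setminus U_i'$ we have $\cN(\cdot,\delta s_i)\le M-\delta$. Cover this set by $C(n,\delta)$ balls of radius $\delta^2s_i\ge r$. It is then covered by $C(n,\delta)\Gamma(M-\delta)(s_i/r)^k$ balls of radius $r$.
\end{itemize}
Summing over $i$ gives
\[
\Gamma(M)\le C_1C_2\rho\,\Gamma(M)+C(n,\delta)\big(1+\Gamma(M-\delta)\big).
\]
Choosing $\rho$ with $C_1C_2\rho\le\frac12$ proves \eqref{eq:rec}.

After at most $\lceil\Lambda/\delta\rceil$ applications of \eqref{eq:rec} we obtain $\Gamma(\Lambda)\le C(n,\Lambda,\eta)$, independently of $r$. This proves the covering statement for $R\le\delta^2$. A ball of radius at most $1$ is covered by $C(n,\delta)$ balls of radius $\delta^2$, and the general case follows.
\end{proof}

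\begin{proof}[Proof of Theorem \ref{thm:rect}]
If $k=0$, then $S$ is finite by Theorem \ref{thm:mink}. Let $k\ge1$ and $\mu=\cH^k\llcorner S$. By Theorem \ref{thm:mink}, $\mu$ is finite and $\mu(B_s(x))\le Cs^k$. By \eqref{eq:beta}, Fubini's theorem and \eqref{eq:dini},
\[
\int\!\!\int_0^{s_0}D^k_\mu(x,s)\frac{ds}s\,d\mu(x)\le C\int\!\!\int_0^{s_0}W(x,s)\frac{ds}s\,d\mu(x)\le C\mu(\R^n)<\infty.
\]
A measurable set of finite $\cH^k$ measure is $k$-rectifiable if $\int_0^1D^k_\mu(x,s)\frac{ds}s<\infty$ at almost all of its points \cite[Corollary 1.3]{AT}. So $S$ is $k$-rectifiable.

Since $W(y,s)\to0$ as $s\to0$ for each $y$, Egorov's theorem exhausts $S$, up to a null set, by measurable sets $S'$ on which this convergence is uniform. At a.e.\ $x\in S'$, the set $S'$ has an approximate tangent space $V_x$. Given $v\in V_x$ with $|v|<1$ and $s_j\to0$, there are $y_j\in S'$ with $(y_j-x)/s_j\to v$. Corollary \ref{cor:two} gives $Q_{x,2s_j}(v)\to0$. Thus every tangent map at $x$ is invariant along $A_x^{-1}V_x$.
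\end{proof}

\appendix
\section{The Packing Estimate}\label{app}

We use the discrete Reifenberg theorem, with the usual induction on scales from \cite{NV}.

\begin{theorem}[{\cite[Theorem 3.4]{NV}}]\label{thm:reif}
There are $\delta_n,C_n>0$ with the following property. Let $k\ge1$, let $B_{r_i}(x_i)\subset B_2$ be disjoint balls, and let $\nu=\sum r_i^k\delta_{x_i}$. Suppose that
\[
\int_{B_\tau(z)}\int_0^\tau D^k_\nu(a,s)\frac{ds}s\,d\nu(a)<\delta_n\tau^k\qquad\text{whenever }B_\tau(z)\subset B_2.
\]
Then $\nu(B_1)\le C_n$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:pack}]
Suppose first that $k=0$. For two distinct centers, \eqref{eq:dist} with $s=|x_i-x_j|$ gives $1\le2C\epsilon_0$. So for small $\epsilon_0$ there is at most one ball.

Let $k\ge1$ and $\mu_t=\sum_{r_i\le t}r_i^k\delta_{x_i}$. We show that
\begin{equation}\label{eq:ind}
\mu_t(B_t(y))\le C_nt^k\qquad\text{for all }y\text{ and all }t\in\{R,R/2,R/4,\dots\}.
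\end{equation}
The case $t=R$ is the lemma. For small $t$ we have $\mu_t=0$. Assume \eqref{eq:ind} at all dyadic scales below $t$. We first note the cruder bound
\begin{equation}\label{eq:crude}
\mu_{\min\{s,t\}}(B_s(z))\le C(n)s^k\qquad\text{for all }z\text{ and }s\le4t.
\end{equation}
Indeed, let $t'$ be the largest dyadic scale not exceeding $\frac12\min\{s,t\}$, so that $t'\ge s/16$. The balls with $r_i\le t'$ are controlled by \eqref{eq:ind} at scale $t'$. By disjointness, at most $C(n)$ of the remaining balls contribute.

Fix $y$, and let $\nu=\mu_t\llcorner B_t(y)$. Let $\nu_s$ be the part of $\nu$ with $r_i\le s$. Take $B_\tau(z)\subset B_{2t}(y)$ and $s\le\tau$. If $B_s(x_i)$ contains no other center, then $D^k_\nu(x_i,s)=0$. If it contains another, then all centers in it have radius at most $s$. Hence \eqref{eq:beta} and \eqref{eq:crude} give
\begin{align*}
\int_{B_\tau(z)}D^k_\nu(a,s)\,d\nu(a)&\le Cs^{-k}\int_{B_\tau(z)}\int_{B_s(a)}\big(W(a,s)+W(a',s)\big)\,d\nu_s(a')\,d\nu_s(a)\\
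&\le C\int_{B_{2\tau}(z)}W(a,s)\,d\nu_s(a).
\end{align*}
By \eqref{eq:dini} and the hypothesis, $\int_{r_i}^\tau W(x_i,s)\frac{ds}s\le2\epsilon_0\log L$ whenever $r_i\le\tau$. Integrating in $s$ and using \eqref{eq:crude} again,
\[
\int_{B_\tau(z)}\int_0^\tau D^k_\nu(a,s)\frac{ds}s\,d\nu(a)\le C\epsilon_0\,\nu_\tau(B_{2\tau}(z))\le C(n,\Lambda,\eta)\,\epsilon_0\,\tau^k.
\]
For $\epsilon_0$ small, Theorem \ref{thm:reif}, rescaled to $B_{2t}(y)$, gives \eqref{eq:ind} at scale $t$.
\end{proof}

\end{document}
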